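\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\jj}{\mathbf{j}}

\title{\bf Asymptotic multi-bump decomposition of the bounded solutions of a Schr\"odinger-Poisson system in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the behavior for large times of the system
$$
\left\{\begin{array}{l}
i\psi_t=-\frac12\Delta\psi+V(x)\psi+\phi\psi-f(\psi)\ \mbox{ in }\R^3,\\
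-\Delta\phi=4\pi|\psi|^2\ \mbox{ in }\R^3,
\end{array}\right.
$$
for nonlinearities such as $|\psi|^{p-2}\psi$ with $3<p<6$. Either $V=0$, or $V$ describes potential wells that remain charged. Without symmetry or smallness, we prove that every solution bounded in $H^1$ becomes the sum of a fixed finite number of bumps and a remainder tending to zero in $L^s$, $2<s<6$. The bumps follow Lipschitz trajectories that separate and have asymptotic velocities. Their profiles stay in compact subsets of $H^1$ and decay faster than every power. For $V=0$ and $3<p<10/3$, this applies to all solutions of finite energy.
\end{abstract}

\section{Introduction}

The subject of this paper is the nonlinear Schr\"odinger-Poisson system
$$
\left\{\begin{array}{l}
i\psi_t=-\frac12\Delta\psi+V(x)\psi+\phi\psi-f(\psi)\ \mbox{ in }\R^3,\\
-\Delta\phi=4\pi|\psi|^2\ \mbox{ in }\R^3.
\end{array}\right.\eqno{(NSP)}
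$$
It models a charged wave that is repelled by its own electric field and may be held together by the local term $f(\psi)$, see Benci \& Fortunato \cite{BF} and Ruiz \cite{Ruiz}. Since $\phi=|x|^{-1}*|\psi|^2$, the system reduces to one nonlocal equation. With
$$
F(s)=\int_0^sf,\qquad \cD(u,\Omega)=\iint_{\Omega\times\Omega}\frac{|u(x)|^2|u(x')|^2}{|x-x'|}\,dx\,dx',\qquad \cD(u)=\cD(u,\R^3),
$$
the flow conserves the charge $M=\int|\psi|^2$ and the energy
$$
E(\psi)=\int\Big(\frac12|\nabla\psi|^2+V|\psi|^2-2F(|\psi|)\Big)dx+\frac12\cD(\psi).
$$

Much of the literature on $(NSP)$ constructs solutions made of localized bumps. For example, Alves \& Yang \cite{AY}, following Ding \& Tanaka \cite{DT}, found standing waves with a bump in each member of a prescribed family of deep wells. The interest of such solutions rests on the expectation that finitely many bumps are all that remains of a \emph{general} solution once the rest has dispersed. This is part of the soliton resolution conjecture, see Soffer \cite{Sof}.

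For the equation without the Poisson term, weak forms of the conjecture were proved for radial solutions by Tao \cite{T1} and Liu \& Soffer \cite{LS}; see also Hassell, Jia \& Wu \cite{HJW} for scattering in space-time cones. The closest result to ours is due to Tao \cite{T2}. In dimension at least five, for nonlinearities that are mass-supercritical and energy-subcritical, he showed that a bounded solution is a free wave plus a bounded number of translates of functions from a compact set, up to a vanishing error. He left open whether these components can collide and split infinitely often, whether they move asymptotically linearly, and whether they decay faster than every power. For $(NSP)$, small localized solutions with $f=V=0$ were described by Hayashi \& Naumkin \cite{HN}, and Bellazzini, Jeanjean \& Luo \cite{BJL} proved global existence below the ground state level.

Here we prove a multi-bump decomposition for $(NSP)$ and answer, for this system, the three questions above. There are three difficulties.

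\medskip
\noindent 1- The argument of \cite{T2} uses the fast decay of free waves in high dimension. In our case the dimension is three and the potential $\phi$ has long range.

\medskip
\noindent 2- Morawetz inequalities fail for a focusing nonlinearity, because the local term has the wrong sign on the bumps, whose number and positions are unknown.

\medskip
\noindent 3- Pieces that separate more slowly than linearly in time must be detected. The Coulomb force acts on the length scale $T^{2/3}$ during a time $T$, so all errors have to be smaller than $T^{2/3}$.

\medskip
We assume the following conditions.
\begin{itemize}
\item[$(V_1)$] $V:\R^3\to\R$ is Lipschitz and has compact support.
\item[$(f_1)$] $f\in C^1([0,\infty),\R)$, $f(0)=0$, and $f(z)=f(|z|)z/|z|$ for complex $z\neq0$.
\item[$(f_2)$] $|f'(s)|\le C(s^{q-2}+s^{p-2})$ for some $3<q\le p<6$.
\end{itemize}
A constant in $V$ is removed by a change of phase. So $(V_1)$ includes the wells $\lambda a(x)+1$ of \cite{AY}, for every $\lambda$, when $a$ is Lipschitz and constant near infinity.

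A \emph{bounded solution} is a solution $\psi\in C([0,\infty),H^1(\R^3))$ with $A=\sup_t\|\psi(t)\|_{H^1}<\infty$. If $p<10/3$, every $H^1$ datum gives a bounded solution, by the conservation laws and the Gagliardo-Nirenberg inequality. When wells are present, we ask that they remain charged:
\begin{itemize}
\item[$(W)$] Either $V\equiv0$, or $\displaystyle\liminf_{t\to\infty}\int_{B(0,L_0)}|\psi(t)|^2dx>0$ for some $L_0$.
\end{itemize}
The second alternative holds, for instance, if $E(\psi)$ is below the infimum of the energy without $V$ at charge $M$, because then $\int V|\psi|^2$ stays below a negative constant.

We can now state the result.

\begin{theorem}\label{main}
Assume $(V_1)$, $(f_1)$ and $(f_2)$, and let $\psi$ be a bounded solution satisfying $(W)$. There are an integer $J\ge0$ and, for $1\le j\le J$, Lipschitz curves $x_j(t)$, vectors $v_j$, compact sets $\cK_j\subset H^1(\R^3)\setminus\{0\}$ and functions $U_j(t)\in\cK_j$ with the following properties.
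\begin{itemize}
\item[(i)] We have
$$
\psi(t,x)=\sum_{j=1}^JU_j\big(t,x-x_j(t)\big)+\cR(t,x),\qquad \lim_{t\to\infty}\|\cR(t)\|_{L^s}=0\quad\forall s\in(2,6).
$$
\item[(ii)] As $t\to\infty$, $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$, and $x_j(t)/t\to v_j$. If $V\not\equiv0$, then $J\ge1$ and $x_1\equiv0$.
\item[(iii)] For every $N$,
$$
\sup_{U\in\cK_j}\int(1+|x|)^N\big(|U|^2+|\nabla U|^2\big)dx<\infty .
$$
\item[(iv)] Each $U\in\cK_j$ is the initial value of a solution $\Psi$, defined for all $t\in\R$, such that $\Psi(t,\cdot+y(t))\in\cK_j$ for a curve $y(t)=v_jt+O(1+|t|^{5/8})$. Here $\Psi$ solves $(NSP)$ if $j=1$, and $(NSP)$ without $V$ if $j\ge2$.
\end{itemize}
\end{theorem}

One consequence is that the ground state level is a threshold for dispersion. Put
$$
H(s)=sf(s)-2F(s),\qquad Q(u)=\int|\nabla u|^2dx+\frac12\cD(u)-3\int H(|u|)\,dx .
$$

\begin{corollary}\label{cor}
Let $V\equiv0$, $f(s)=s^{p-1}$ with $10/3<p<6$, and
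$$
\gamma(M)=\inf\{E(u):\ 0<\|u\|_{L^2}^2\le M,\ Q(u)=0\}.
$$
If $\psi(0)\in H^1$ has charge $M$, $E(\psi(0))<\gamma(M)$ and $Q(\psi(0))>0$, then $\psi$ is global and $\|\psi(t)\|_{L^s}\to0$ for all $s\in(2,6)$.
\end{corollary}

Up to scaling, $\gamma(M)$ is the level studied in \cite{BJL}. It is attained by a standing wave when $M$ is small, so the threshold is sharp for such $M$.

Theorem \ref{main} is not the full resolution conjecture. We do not prove that the solutions in (iv) are standing or travelling waves, that the charges of the bumps converge, that the $v_j$ are distinct, or that $\cR$ is a modified free wave. We do not treat $2<p\le3$.

The main idea of the proof is to choose the Morawetz weight, at each time, by solving an auxiliary maximization problem over measures. The maximizer is automatically almost affine wherever the solution concentrates, so the focusing term can be absorbed. This shows that a first moment of the charge is convex in time up to an error $T^{3/5}$. Since $3/5<2/3$, the Coulomb term dominates the error and forces each limit of translates of $\psi$ to consist of a single bump.

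Taking a maximum of convex functions adapted to clusters is an idea of Graf \cite{Graf} for the linear $N$-body problem, and our penalization resembles convex clustering in statistics \cite{HJBV}. The sign of the Coulomb term in localized virial identities was used by Lenzmann \& Lewin \cite{LL}. Dodson \& Murphy \cite{DM} absorb a focusing term in a Morawetz identity below the ground state. The study of limit solutions through monotonicity goes back to Martel \& Merle \cite{MM}.

\section{The virial identity and the limit solutions}

From now on $\psi\ne0$ is a bounded solution, $\rho=|\psi|^2$ and $\jj=\mathrm{Im}(\bar\psi\nabla\psi)$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $B_r=B(0,r)$, and fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Condition $(W)$ is not used before Corollary \ref{center}, and until then the constants $c,C$ depend only on $A$, $f$ and $V$.

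We use the standard subcritical theory \cite[Chapter 4]{Caz}. The Cauchy problem is locally well posed in $H^1$, and a weak solution bounded in $H^1$ coincides with the strong solution. Also, Strichartz estimates give $\theta\in(0,1)$ such that every solution bounded by $A$ in $H^1$ satisfies
\begin{equation}\label{duh}
\|\psi(t+\tau)-e^{i\tau\Delta/2}\psi(t)\|_{H^1}\le C\tau^\theta,\qquad 0\le\tau\le1 .
\end{equation}

Let $b(t,x)$ be smooth, with $b_t$, $b_{tt}$, $\nabla b_t$ and the space derivatives of orders one to four bounded. Set
$$
\cM_b(t)=\int(b_t\,\rho+\nabla b\cdot\jj)\,dx .
$$
If $b(t,\cdot)$ is bounded, then $\cM_b=\frac{d}{dt}\int b\rho$. The usual virial identity reads
\begin{equation}\label{vir}
\cM_b'=\cG_b-\int\Big(\frac14\rho\,\Delta^2b+H(|\psi|)\,\Delta b+\rho\,\nabla V\cdot\nabla b\Big)dx,
\end{equation}
where
\begin{align*}
\cG_b={}&\int\big(b_{tt}\,\rho+2\nabla b_t\cdot\jj+\nabla^2b(\nabla\psi,\nabla\bar\psi)\big)dx\\
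&+\frac12\iint\frac{(\nabla b(x)-\nabla b(x'))\cdot(x-x')}{|x-x'|^3}\rho(x)\rho(x')\,dx\,dx' .
\end{align*}
If $b$ is convex in $(t,x)$, both integrands in $\cG_b$ are nonnegative. Indeed, with $u=|\psi|$, the first one equals $\nabla^2b(\nabla u,\nabla u)$ plus the space-time Hessian of $b$ evaluated on the vector $(u,\jj/u)$.

\subsection{Technical lemmas}

The assumption $q>3$ enters through the next lemma.

\begin{lemma}\label{local}
There is $\vartheta>0$ with the following property. Let $u\ge0$, $\|u\|_{H^1}\le A$, $\ell\ge1$, $B=B(y,\ell)$, $B^*=B(y,2\ell)$ and $\mu=\int_{B^*}u^2$. Then
$$
\int_B|H(u)|\,dx\le C\mu^\vartheta\Big(\int_{B^*}|\nabla u|^2dx+\cD(u,B^*)+\ell^{-2}\mu\Big).
$$
\end{lemma}

\begin{proof}
Call $X$ the last bracket and let $\zeta=\chi((\cdot-y)/\ell)u$. Then $\|\nabla\zeta\|_2^2\le C\min\{X,1\}$. As observed by Lions \cite{L2},
$$
4\pi\int\zeta^3=\int\nabla\zeta\cdot\nabla(|x|^{-1}*\zeta^2)\le C\|\nabla\zeta\|_2\,\cD(\zeta)^{1/2}\le CX .
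$$
For $10/3\le s<6$, the Gagliardo-Nirenberg inequality gives
$$
\int\zeta^s\le C\mu^{(6-s)/4}\|\nabla\zeta\|_2^{3(s-2)/2}\le C\mu^{(6-s)/4}X .
$$
H\"older's inequality between the exponents $3$ and $10/3$ gives a positive power of $\mu$ for $3<s<10/3$ as well. Finally, $|H(u)|\le C(u^q+u^p)$ and $\mu\le A^2$.
\end{proof}

\begin{lemma}\label{absorb}
Let $b$ be convex in $(t,x)$ and fix $t$. Let $B_i=B(y_i,\ell_i)$, $\ell_i\ge1$, be balls whose doubles $B_i^*$ have overlap bounded by an absolute constant, and let $\mu_i=\int_{B_i^*}\rho$. Suppose that $\Delta b\le w_i$ and $\nabla^2b\ge(w_i/\Lambda_i)I$ on $B_i^*$. If $\sup_i\Lambda_i\mu_i^\vartheta$ is small enough, then
$$
\int_{\cup B_i}|H(|\psi|)|\,\Delta b\,dx\le\frac12\cG_b+C\sum_iw_i\ell_i^{-2}\mu_i .
$$
\end{lemma}

\begin{proof}
With $u=|\psi|$, the lower bound on $\nabla^2b$ gives
$$
\sum_i\frac{w_i}{\Lambda_i}\Big(\int_{B_i^*}|\nabla u|^2dx+\cD(u,B_i^*)\Big)\le C\cG_b .
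$$
Multiply the inequality of Lemma \ref{local} by $w_i$ and sum.
\end{proof}

\subsection{Limit solutions}

Let $t_n\to\infty$ and $x_n\in\R^3$. The functions $\psi(t_n+t,x_n+x)$ are bounded in $H^1$, and their time derivatives are bounded in $H^{-1}$. Along a subsequence they converge to some $\Psi(t,x)$, weakly in $H^1$ and strongly in $L^s_{loc}$ for $s<6$, locally uniformly in $t\in\R$. We call $\Psi$ a \emph{limit solution}.

Charge at distance larger than $r$ contributes at most $M/r$ to $\phi$, so we can pass to the limit in the equation. If $|x_n|\to\infty$ or $V\equiv0$, then $\Psi$ solves $(NSP)$ without $V$, and we call it \emph{free}. Otherwise we may assume that $(x_n)$ converges. Then $\Psi$ is a translate of a limit with $x_n=0$, which solves $(NSP)$, and we call it \emph{trapped}. In both cases the charge of $\Psi$ is constant.

Differentiating in time the integral of $\rho$ against a cutoff of radius $Kt$, we get
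\begin{equation}\label{speed}
\int_{|x|\ge2Kt}\rho(t)\,dx\le\int_{|x|\ge Kt}\rho(0)\,dx+\frac CK .
\end{equation}
Hence $x_n/t_n$ is bounded if $\Psi\ne0$. We then assume that $x_n/t_n\to v$, and call $v$ the \emph{velocity} of $\Psi$. A space-time translate of $\Psi$ is a limit solution with the same velocity. If $\Psi$ is free, a Galilean transformation turns it into a solution with modulus $|\Psi(t,x+vt)|$. We refer to this as reducing to $v=0$. It does not affect Lemmas \ref{local} and \ref{absorb}, whose constants involve only the modulus.

\section{An auxiliary problem}

Our basic weight is
$$
\Phi_0(x)=\frac6{\pi^2}\sum_{n\ge1}\frac{\sqrt{4^n+|x|^2}-2^n}{n^2}.
$$
It is smooth, radial and convex, $|\nabla\Phi_0|<1$, and $|\nabla\Phi_0|\to1$ at infinity. Moreover,
\begin{equation}\label{phi0}
|\partial^\beta\Phi_0(x)|\le C_\beta\langle x\rangle^{1-|\beta|},\qquad
\nabla^2\Phi_0(x)\ge\frac{c}{\langle x\rangle\log^2(2+|x|)}\,I,
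\end{equation}
where the lower bound comes from a term with $2^n$ comparable to $\langle x\rangle$. We call $\Phi_1$ \emph{admissible} if $\Phi_1-\Phi_0\in C_c^\infty$ and $\frac12\nabla^2\Phi_0\le\nabla^2\Phi_1\le2\nabla^2\Phi_0$. By convexity, $|\nabla\Phi_1|\le1$. For such $\Phi_1$ and $v\in\R^3$, define
\begin{equation}\label{defg}
\Phi(t,x)=\Phi_1(x-vt)+2\Phi_0(x),\qquad g(t)=\int_0^t\cM_\Phi(s)\,ds .
\end{equation}
The function $g$ replaces $\int\Phi\rho$, which may be infinite. For a density $\sigma\ge0$, let
$$
\cI_r(\sigma,y)=\iint_{x,x'\in B(y,20r),\ |x-x'|\ge r}\sigma(x)\sigma(x')\,dx\,dx' .
$$
This section is devoted to the following estimate.

\begin{proposition}\label{key}
There are constants $R_0,C_1,c,C$, independent of $v$ and $\Phi_1$, such that for each $R\ge R_0$ there is a continuous function $G$ with $|G-g|\le CR$ on $[0,\infty)$ and
$$
G''(t)\ge\frac{c}{r^2\log^2r}\,\cI_r(\rho(t),vt)-CR^{-7/3}\qquad\forall r\ge C_1R,
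$$
in the sense of distributions.
\end{proposition}

Let $R$ be large, and put
$$
\delta=\frac1{30},\quad \varepsilon=R^{-3},\quad \ell=R^{2/3},\quad \ell'=\ell\log^2R,\quad k(\xi)=(\varepsilon^2+|\xi|^2)^{\frac{1+\delta}2}.
$$
Note that $\varepsilon^\delta=R^{-1/10}$ and
\begin{equation}\label{hk}
\delta(\varepsilon^2+|\xi|^2)^{\frac{\delta-1}2}I\le\nabla^2k(\xi)\le2(\varepsilon^2+|\xi|^2)^{\frac{\delta-1}2}I .
\end{equation}
Let $\mathcal P$ be the set of nonnegative measures of mass $M$ on $\overline{B_3}$. For $\nu\in\mathcal P$, set $K_\nu=Rk+R^{8/9}\,k*\nu$ and
\begin{equation}\label{dual}
\Gamma_\nu(t,x)=\min_z\{\Phi(t,z)+K_\nu^*(x-z)\}=\max_{|\xi|\le3}\{x\cdot\xi-\Phi^*(t,\xi)-K_\nu(\xi)\}.
\end{equation}
The star denotes the Legendre transform in space, and the two expressions agree by convex duality. The first shows that $\Gamma_\nu$ is convex in $(t,x)$, with space-time Hessian at most that of $\Phi$ at the minimizer $z$. The minimum is nondegenerate, so $\Gamma_\nu$ is smooth. The optimal $z$ and $\xi$ satisfy
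\begin{equation}\label{opt}
\begin{gathered}
\xi=\nabla\Gamma_\nu(t,x)=\nabla\Phi(t,z),\qquad x=z+\nabla K_\nu(\xi),\\
\nabla^2\Gamma_\nu(t,x)=\big(\nabla^2\Phi(t,z)^{-1}+\nabla^2K_\nu(\xi)\big)^{-1}.
\end{gathered}
\end{equation}
In particular, $|\Gamma_\nu-\Phi|\le CR$, $|x-z|\le CR$ and $\nabla^2\Gamma_\nu\le CR^{-1}I$.

Let $\eta$ be the multiple of $e^{-\langle x\rangle}$ with integral one, and $\eta_\ell=\ell^{-3}\eta(\cdot/\ell)$. The weights that we use are
$$
b_\nu=\Gamma_\nu*\eta_\ell,\qquad w_\nu=\Delta b_\nu .
$$

\begin{lemma}\label{weights}
For all $\nu\in\mathcal P$ we have $|b_\nu-\Phi|\le CR$,
$$
0\le w_\nu\le\frac CR,\qquad |\Delta w_\nu|\le CR^{-7/3},\qquad w_\nu(t,x)\le e^{|x-x'|/\ell}w_\nu(t,x'),
$$
and
\begin{equation}\label{iso}
\nabla^2b_\nu\ge\frac{c}{\log^2R}\,(\Delta b_\nu-CR^{-3})\,I .
\end{equation}
\end{lemma}

\begin{proof}
Everything except \eqref{iso} follows from the bounds on $\Gamma_\nu$, together with $|\Delta\eta|\le C\eta$ and $\eta(x+h)\le e^{|h|}\eta(x)$.

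By \eqref{phi0}, $\Phi_0$ satisfies an inequality of the form \eqref{iso}: distinguish $|x|\le R^3$ from $|x|>R^3$. So does $\Phi$. Thus at each $z$, either $\Delta\Phi\le CR^{-3}$, or the ratio of the extreme eigenvalues of $\nabla^2\Phi$ is at most $C\log^2R$. In the first case $\Delta\Gamma_\nu\le CR^{-3}$, by \eqref{opt}. In the second case, note that this ratio is at most $2/\delta$ for $\nabla^2K_\nu$, by \eqref{hk}. An upper bound on the ratio is preserved by sums and inverses, so it is at most $C\log^2R$ for $\nabla^2\Gamma_\nu$. Hence $\Gamma_\nu$ satisfies \eqref{iso}, and it remains to convolve with $\eta_\ell$.
\end{proof}

Write $[\nu,\nu']=\iint k(\xi-\xi')\,d\nu(\xi)\,d\nu'(\xi')$. The auxiliary problem is
$$
\max_{\nu\in\mathcal P}\cJ(t,\nu),\qquad
\cJ(t,\nu)=g(t)+\int(b_\nu-\Phi)\rho(t)\,dx+\frac12R^{8/9}[\nu,\nu].\leqno{(A_t)}
$$
By \eqref{dual}, $\cJ$ is continuous when $\mathcal P$ carries the weak-$*$ topology, for which it is compact. So the maximum is attained and depends continuously on $t$.

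\begin{lemma}\label{flat}
Let $\nu$ solve $(A_t)$. If $R$ is large, then at time $t$:
\begin{itemize}
\item[(i)] $w_\nu(y)\le R^{-3}$ whenever $\int_{B(y,2\ell)}\rho\ge R^{-1/9}$;
\item[(ii)] $|\nabla b_\nu|\le CR^{-3}$ on the support of $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu'\in\mathcal P$ be the image of the measure $(\rho*\eta_\ell)\,dx$ under $\nabla\Gamma_\nu$. We claim that $\nu'=\nu$. Taking $\xi=\nabla\Gamma_\nu(x)$ in \eqref{dual},
$$
\Gamma_{\nu'}(x)-\Gamma_\nu(x)\ge R^{8/9}\big(k*(\nu-\nu')\big)(\nabla\Gamma_\nu(x)).
$$
We integrate against $\rho*\eta_\ell$ and get
$$
0\ge\cJ(t,\nu')-\cJ(t,\nu)\ge-\frac12R^{8/9}[\nu-\nu',\nu-\nu'] .
$$
On the other hand,
$$
k(\xi)=c\int_0^\infty\big(1-e^{-\tau(\varepsilon^2+|\xi|^2)}\big)\tau^{-\frac{3+\delta}2}\,d\tau,
$$
and Gaussians are strictly positive definite. Thus $[\sigma,\sigma]<0$ for every nonzero signed measure $\sigma$ on $\overline{B_3}$ of total mass zero. The claim follows.

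(i) Let $S=\nabla\Gamma_\nu(\overline{B(y,\ell')})$. By the claim, $\nu(S)\ge cR^{-1/9}$. Let $d$ be the diameter of $S$, attained at the images $\xi,\xi'$ of two points $x,x'$ of the ball. Every point of the segment $[\xi,\xi']$ is within $d$ of every point of $S$. Therefore, on this segment,
$$
\nabla^2K_\nu\ge cR^{7/9}(\varepsilon^2+d^2)^{\frac{\delta-1}2}I .
$$
By \eqref{opt} and the convexity of $\Phi$,
$$
2\ell'd\ge(x-x')\cdot(\xi-\xi')\ge cR^{7/9}(\varepsilon^2+d^2)^{\frac{\delta-1}2}d^2 .
$$
If $d\ge\varepsilon$, this gives $R^{-1/10}\le d^\delta\le CR^{-1/9}\log^2R$, which is false for large $R$. So $d<\varepsilon$, and
$$
w_\nu(y)=\int\nabla\eta_\ell(y-x)\cdot\big(\nabla\Gamma_\nu(x)-\nabla\Gamma_\nu(y)\big)dx\le\frac C\ell\big(\varepsilon+e^{-c\log^2R}\big)\le R^{-3}.
$$

(ii) At the minimum point $z_0$ of $\Phi(t,\cdot)$ we have $|\nabla\Phi_0(z_0)|\le1/2$, so $|z_0|\le C$. Let $|x|\le\ell'$, with $z,\xi$ as in \eqref{opt}. Since $(z-z_0)\cdot\xi\ge0$,
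$$
C\ell'|\xi|\ge\nabla K_\nu(\xi)\cdot\xi\ge R(\varepsilon^2+|\xi|^2)^{\frac{\delta-1}2}|\xi|^2-CR^{8/9}|\xi| .
$$
If $|\xi|\ge\varepsilon$, then $|\xi|^\delta\le CR^{-1/9}$, which is again false. Hence $|\nabla\Gamma_\nu|\le\varepsilon$ on $B_{\ell'}$, and (ii) follows by convolution.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $G(t)=\max_\nu\cJ(t,\nu)$. Then $|G-g|\le CR$. Fix $t_0>0$ and a solution $\nu$ of $(A_{t_0})$, and write $b=b_\nu$, $w=w_\nu$. The $C^2$ function $\cJ(\cdot,\nu)$ touches $G$ from below at $t_0$, and its derivative is $\cM_b$. We estimate \eqref{vir} at $t_0$.

Cover $\R^3$ by balls $B(y_i,\ell)$ whose doubles have bounded overlap, and let $C_2$ be a large constant. The balls with $w(y_i)\le C_2R^{-3}$ contribute at most $CR^{-3}$ to $\int|H|w$. For the other balls, Lemma \ref{flat}(i) gives $\mu_i<R^{-1/9}$, and Lemma \ref{weights} allows us to take $w_i=e^2w(y_i)$ and $\Lambda_i=C\log^2R$ in Lemma \ref{absorb}. These balls contribute at most $\frac12\cG_b+CR^{-7/3}$. Using also Lemma \ref{flat}(ii) and the bound on $\Delta w$, we get
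$$
\cM_b'(t_0)\ge\frac12\cG_b-CR^{-7/3}.
$$

Now let $x,x'\in B(vt_0,20r)$ with $|x-x'|\ge r\ge C_1R$, and let $|h|\le\ell$. Let $z,\xi$ and $z',\xi'$ correspond to $x-h$ and $x'-h$ in \eqref{opt}. If $C_1$ is large, then $z,z'\in B(vt_0,21r)$ and $|z-z'|\ge r/2$. By the convexity of $K_\nu$ and \eqref{phi0},
$$
(\xi-\xi')\cdot(x-x')\ge(\xi-\xi')\cdot(z-z')\ge\frac{cr}{\log^2r}.
$$
For $|h|>\ell$ the left side is nonnegative. Averaging against $\eta_\ell(h)$, we obtain
$$
\cG_b\ge\frac{c}{r^2\log^2r}\,\cI_r(\rho(t_0),vt_0).
$$

The right side of the desired inequality is continuous in $t$. Subtract a second primitive of it from $G$. The result is touched from below, at every point, by a $C^2$ function whose second derivative at that point is nonnegative. It is therefore convex.
\end{proof}

\section{The localization of the limit solutions}

We write $\DD_Tg(t)=g(t+T)+g(t-T)-2g(t)$, and note that
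\begin{equation}\label{double}
\DD_{2T}g(t)=2\DD_Tg(t)+\DD_Tg(t+T)+\DD_Tg(t-T).
\end{equation}
Proposition \ref{key} with $R=T^{3/5}$ gives, for $t\ge T\ge T_0$ and $r\ge C_1T^{3/5}$,
\begin{equation}\label{conv}
\DD_Tg(t)\ge\frac{c}{r^2\log^2r}\int_{-T}^T(T-|s|)\,\cI_r\big(\rho(t+s),v(t+s)\big)ds-CT^{3/5}.
\end{equation}
Let $g_v$ denote the function \eqref{defg} with $\Phi_1=\Phi_0$.

\begin{lemma}\label{vel}
As $t\to\infty$, $g_v(t)/t$ converges to a limit $\Lambda(v)$, locally uniformly in $v$. The measures $t^3\rho(t,t\xi)\,d\xi$ converge narrowly to a finite measure $\mu_\infty$.
\end{lemma}

\begin{proof}
By Proposition \ref{key}, $g_v$ is within $CT^{3/5}$ of a convex function on $[0,T]$. Since $g_v(0)=0$,
$$
\frac{g_v(t)}t\le\frac{g_v(T)}T+Ct^{-2/5}
$$
for large $t\in[T/2,T]$. By dyadic summation, the same holds for all $T\ge t$. As $g_v(t)/t$ is bounded, it converges. Moreover,
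$$
g_v(t)-g_0(t)=\int\big(\Phi_0(x-vt)-\Phi_0(x)\big)\rho(t)\,dx,
$$
so $g_v(t)/t$ is $M$-Lipschitz in $v$ and the convergence is locally uniform.

The measures are tight by \eqref{speed}. By the last formula, any limit point $\mu_\infty$ satisfies
$$
\Lambda(v)-\Lambda(0)=\int(|\xi-v|-|\xi|)\,d\mu_\infty(\xi).
$$
Hence $\mu_\infty=-\frac1{8\pi}\Delta^2\Lambda$, and the limit point is unique.
\end{proof}

\begin{lemma}\label{two}
Let $\Psi\ne0$ be a limit solution with velocity $v$. Put
$$
\sigma(t,x)=|\Psi(t,x+vt)|^2,\qquad h_{y,r}(t)=\int\chi\Big(\frac{x-y}r\Big)\sigma(t,x)\,dx .
$$
For all $t\in\R$, $y\in\R^3$ and $T\ge T_0$,
\begin{align}
\min_{|s|\le T}\cI_r(\sigma(t+s),y)&\le CT^{-7/5}\,r^2\log^2r &&\text{if } r\ge C_1T^{3/5},\label{e1}\\
\max_{|s|\le T}|h_{y,r}(t+s)-h_{y,r}(t)|&\le CT^{3/5}\,r^{-1}\log^2r &&\text{if } r\ge2.\label{e2}
\end{align}
\end{lemma}

\begin{proof}
Let $\Psi$ be the limit along $(t_n,x_n)$, and let $v_n=x_n/t_n$. Choose $T_n\in[t_n/4,t_n/2]$ of the form $2^iT$. By Lemma \ref{vel}, $\DD_{T_n}g_{v_n}(t_n)=o(t_n)$. By \eqref{double} and \eqref{conv}, summed over the dyadic scales between $T$ and $T_n$,
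$$
\frac{\DD_Tg_{v_n}(t_n)}T\le\frac{\DD_{T_n}g_{v_n}(t_n)}{T_n}+CT^{-2/5}.
$$
Therefore
\begin{equation}\label{budget}
\limsup_n\DD_Tg_{v_n}(t_n)\le CT^{3/5}.
\end{equation}
Passing to the limit in \eqref{conv}, we get \eqref{e1} for $(t,y)=(0,0)$. The general case follows by translating $\Psi$.

By \eqref{phi0}, both functions $\Phi_0\pm c\,r(\log r)^{-2}\chi(\cdot/r)$ are admissible if $c$ is small. We apply \eqref{conv} to them, drop the integral, and use \eqref{budget}. After translating $\Psi$, we find that $h=h_{y,r}$ satisfies
$$
|\DD_Th(t)|\le CT^{3/5}r^{-1}\log^2r\qquad\forall t\in\R,\ T\ge T_0 .
$$
Now iterate the identity
$$
h(t+T)-h(t)=\tfrac12\big(h(t+2T)-h(t)\big)-\tfrac12\DD_Th(t+T).
$$
Since $h$ is bounded, we get $|h(t+T)-h(t)|\le CT^{3/5}r^{-1}\log^2r$ for all $t$ and $T\ge T_0$. For $|s|\le T$, compare both $h(t+s)$ and $h(t)$ with $h(t-2T)$.
\end{proof}

The next result says that a limit solution has only one bump.

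\begin{proposition}\label{tight}
For every limit solution $\Psi$ and every $t$, there is a point $y(t)$ such that
$$
\int_{|x-y(t)|\ge r}|\Psi(t)|^2dx\le Cr^{-1/22}\qquad\forall r\ge1 .
$$
\end{proposition}

\begin{proof}
We may assume that the charge $m$ of $\Psi$ is positive. We regard $\sigma=\sigma(t)$ as a measure.

\emph{Step 1.} There is $r_0$ such that, for all $r\ge r_0$ and all $y$,
\begin{equation}\label{pair}
\iint_{x,x'\in B(y,8r),\ |x-x'|\ge r}\sigma(x)\sigma(x')\,dx\,dx'\le Cr^{-1/11}.
\end{equation}
Indeed, take $T=r^{3/2}$. By \eqref{e1}, there is $|s|\le T$ with $\cI_{r/2}(\sigma(t+s),y)\le Cr^{-1/11}$. Cover $B(y,8r)$ by a bounded number of balls $B(y_i,r/16)$ centered in it, and let $h_i=h_{y_i,r/16}$. Suppose that the balls of indices $i$ and $i'$ contain two points at distance at least $r$. Then the supports of the corresponding cutoffs lie in $B(y,10r)$ and are at distance at least $r/2$. So $h_i(t+s)h_{i'}(t+s)\le Cr^{-1/11}$. By \eqref{e2}, each $h_i$ changes by at most $Cr^{-1/11}$ between the times $t+s$ and $t$. Summing over such pairs gives \eqref{pair}.

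\emph{Step 2.} Let $r_*$ be the least number $2^nr_0$, $n\ge0$, for which some ball $B(y,r_*)$ has mass at least $m/2$. For $r\ge r_*$, apply \eqref{pair} to $x\in B(y,r)$ and $2r\le|x'-y|<4r$. Summing over dyadic radii,
\begin{equation}\label{out}
\sigma\{|x-y|\ge2r\}\le Cm^{-1}r^{-1/11}\qquad\forall r\ge r_* .
\end{equation}
Suppose that $r_*\ge4r_0$. By \eqref{pair} with $r=r_*/4$, there is a point $x$ such that $B(y,2r_*)\setminus B(x,r_*/4)$ has mass at most $Cm^{-1}r_*^{-1/11}$. The minimality of $r_*$ and \eqref{out} give
$$
\frac m2>\sigma(B(x,r_*/4))\ge m-Cm^{-1}r_*^{-1/11}.
$$
So $r_*\le C_3m^{-22}$. This also holds if $r_*<4r_0$, because $m\le A^2$.

For $r\ge2C_3m^{-22}$, \eqref{out} bounds the mass outside $B(y,r)$ by $Cr^{-1/22}$. For smaller $r$, we have $m\le Cr^{-1/22}$. Thus we can take $y(t)=y+vt$.
\end{proof}

\begin{lemma}\label{gap}
Let $\Psi$ be a free limit solution with charge $m>0$. Some weak $H^1$ limit $u$ of functions of the form $|\Psi(s_n,\cdot+y_n)|$ satisfies $\|u\|_2^2=m$ and $Q(u)\le0$. Consequently $m\ge c$.
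\end{lemma}

\begin{proof}
Reduce to $v=0$. Let $T\to\infty$ and $L=T^{5/8}$. By \eqref{e2} and the conservation of charge, the charge of $\Psi(t)$ outside $B_{2L}$ tends to zero uniformly for $0\le t\le T$. By interpolation, so does the integral of $|H(|\Psi|)|$ over that set.

Take $b=L^2b_0(x/L)$, where $b_0$ is smooth and convex, equals $|x|^2/2$ on $B_3$, and has bounded derivatives. Then $\cM_b=O(L)$, so $\cM_b'(s_T)=O(L/T)$ for some $s_T\in[0,T]$. By \eqref{vir}, the function $u_T=|\Psi(s_T)|$ satisfies
$$
\int_{B_{3L}}|\nabla u_T|^2dx+\frac12\cD(u_T,B_{3L})\le3\int H(u_T)\,dx+o(1).
$$
By Proposition \ref{tight}, $|y(s_T)|\le2L+O(1)$. Along a sequence, $u_T(\cdot+y(s_T))$ converges to some $u$, weakly in $H^1$ and strongly in $L^s$ for $2\le s<6$. Then $\|u\|_2^2=m$ and $Q(u)\le0$. Lemma \ref{local} with $\ell\to\infty$ now yields
$$
\|\nabla u\|_2^2+\tfrac12\cD(u)\le Cm^\vartheta\big(\|\nabla u\|_2^2+\cD(u)\big),
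$$
and so $m\ge c$.
\end{proof}

From now on we assume $(W)$. If $V\not\equiv0$, the constants may also depend on $L_0$ and on the lower limit in $(W)$.

\begin{corollary}\label{center}
There is $m_0>0$ such that every nonzero limit solution has charge at least $m_0$. Its centers satisfy
\begin{equation}\label{drift}
|y(t+s)-y(t)-vs|\le C(1+|s|^{5/8}).
\end{equation}
For a trapped limit with $x_n=0$, we have $v=0$ and can take $y\equiv0$.
\end{corollary}

\begin{proof}
By $(W)$, a trapped limit with $x_n=0$ has a fixed positive charge in $B_{L_0}$ at all times. So its centers are uniformly bounded and can be replaced by $0$. For free limits, the lower bound is Lemma \ref{gap}, and \eqref{drift} follows from Proposition \ref{tight} and \eqref{e2}, with $T=|s|+C$ and $r=T^{5/8}$.
\end{proof}

\section{The decay and the regularity of the limit solutions}

\begin{proposition}\label{decay}
For every $\alpha>0$ there is $C_\alpha$ such that all nonzero limit solutions satisfy
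\begin{equation}\label{alpha}
\int_{|x-y(t)|\ge r}|\Psi(t)|^2dx\le C_\alpha r^{-\alpha}\qquad\forall t\in\R,\ r\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
We know \eqref{alpha} for $\alpha=1/22$. We assume it for some $\alpha$ and prove it for $\alpha+1/40$. Constants may now depend on $\alpha$. We reduce to $t=0$, $y(0)=0$ and $v=0$, and let $\rho$, $\cM$ and $\cG$ refer to $\Psi$. Let $\kappa=\min\{1/64,1/(50\alpha)\}$. For large $R$, put
$$
T=R^{31/20},\qquad \varrho=R^{1-\kappa},\qquad e(R)=\varrho^{-\alpha}.
$$
For $|t|\le2T$, \eqref{drift} gives $|y(t)|\le CR^{31/32}\le\varrho/4$. So the charge outside $B_{\varrho/2}$ is at most $Ce(R)$.

\emph{Step 1: a weight that is flat on the bump.} Fix an integer $N$ with $\kappa N\ge\alpha+4$. Let $\Theta$ be smooth and convex on $[0,\infty)$, with $\Theta(0)=0$, $\Theta'(s)=s^N$ for $s\le1/2$ and $\Theta'(s)=1$ for $s\ge1$. Set
$$
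b_R=R\,\Theta(\Phi_0/R),\qquad \omega=\min\{1,\langle x\rangle/R\}^N .
$$
Then $b_R$ is convex and $|b_R-\Phi_0|\le R$. By \eqref{phi0},
\begin{equation}\label{bR}
|\partial^\beta b_R|\le C\omega\langle x\rangle^{1-|\beta|}\ \ (|\beta|\le4),\qquad
\nabla^2b_R\ge\frac{c\,\omega}{|x|\log^2|x|}\,I\ \ (|x|\ge2).
\end{equation}
On $B_\varrho$, which contains the support of $V$, all these derivatives are $O(R^{-\alpha-3})$. Everywhere, $\omega\langle x\rangle^{-3}\le R^{-3}$.

Cover the complement of $B_\varrho$ by balls $B(y_i,|y_i|/4)$, $|y_i|\ge\varrho$, whose doubles have bounded overlap. Lemma \ref{absorb} applies, since $\Lambda_i=C\log^2|y_i|$ and $\mu_i\le C|y_i|^{-\alpha}$. Thus $G_R(t)=\int_0^t\cM_{b_R}$ satisfies
\begin{equation}\label{GR}
G_R''\ge\frac12\cG_{b_R}-CR^{-3}e(R)\qquad\text{for }|t|\le2T .
\end{equation}

\emph{Step 2: summation over scales.} Let $R'=2^{20/31}R$, which corresponds to the time $2T$. For $|t|\le2T$,
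$$
|G_R(t)-G_{R'}(t)|=\Big|\int(b_R-b_{R'})\big(\rho(t)-\rho(0)\big)dx\Big|\le CRe(R).
$$
From \eqref{double}, \eqref{GR} and $T^2\le R^4$, we deduce
$$
\frac{\DD_TG_R(0)}T\le\frac{\DD_{2T}G_{R'}(0)}{2T}+C\,\frac{Re(R)}T .
$$
The left side tends to zero as $R\to\infty$, because $|G_R'|\le\|\Psi\nabla b_R\|_2\|\nabla\Psi\|_2\to0$ uniformly for $|t|\le T$. Iterating the inequality, we get $\DD_TG_R(0)\le CRe(R)$. Then \eqref{GR} gives
\begin{equation}\label{intG}
\int_{-T/2}^{T/2}\cG_{b_R}\,dt\le C\,\frac{Re(R)}T .
\end{equation}

\emph{Step 3: the charge in a shell.} Let $S=\{R/2\le|x|\le4R\}$. The ball $B_\varrho$ carries a charge at least $m_0/2$. Pairing its points with those of $S$ in the Coulomb term, and using \eqref{bR}, we find
$$
\frac1R\int_S|\nabla\Psi|^2dx+\frac1{R^2}\int_S\rho\,dx\le C\log^2R\;\cG_{b_R}.
$$
Let $h(t)$ be the integral of $\rho(t)$ against a cutoff supported in $S$, equal to one for $R\le|x|\le2R$, with gradient $O(1/R)$. Then $h\le CR^2\log^2R\;\cG_{b_R}$ and, by the Cauchy-Schwarz inequality, $|h'|\le CR^{1/2}\log^2R\;\cG_{b_R}$. By \eqref{intG},
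\begin{align*}
h(0)\le\int_{-T/2}^{T/2}\Big(\frac hT+|h'|\Big)dt
&\le C\big(R^{-1/10}+R^{-1/20}\big)e(R)\log^2R\\
&\le CR^{-\alpha-1/40}.
\end{align*}
A sum over dyadic shells completes the induction.
\end{proof}

\begin{proposition}\label{compact}
The functions $\Psi(0,\cdot+y(0))$, where $\Psi$ runs over the nonzero limit solutions, form a precompact subset of $H^1$. They satisfy the bounds of Theorem \ref{main}(iii).
\end{proposition}

\begin{proof}
Let $P_\lambda$ be a smooth Littlewood-Paley projection to frequencies of size $\lambda\ge1$, and let $\tau=\lambda^{-1/2}$. By \eqref{duh},
$$
\|P_\lambda\Psi(0)\|_2^2\le\big|\langle P_\lambda^2e^{i\tau\Delta/2}\Psi(0),\Psi(\tau)\rangle\big|+C\lambda^{-1}\tau^\theta\|P_\lambda\Psi(0)\|_2 .
$$
By Proposition \ref{decay} and \eqref{drift}, $\Psi(0)$ and $\Psi(\tau)$ are supported in $B(y(0),\lambda^{1/4})$ up to $L^2$ errors $O(\lambda^{-10})$. For $|x|\le2\lambda^{1/4}$, the kernel of $P_\lambda^2e^{i\tau\Delta/2}$ decays faster than any power of $\lambda$. This follows by integration by parts, since $\lambda\tau=\lambda^{1/2}$ is much larger than $|x|$.

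Hence the scalar product is $O(\lambda^{-10})$, and $\|P_\lambda\Psi(0)\|_2\le C\lambda^{-1-\theta/2}$. So $\Psi(0)$ is uniformly bounded in $H^{1+\theta/4}$. Interpolation with \eqref{alpha} on dyadic shells gives the decay of the gradient, and Rellich's theorem gives the precompactness.
\end{proof}

\section{Proof of the main theorem}

By Proposition \ref{tight}, we can fix $L$ such that every limit solution has charge at most $m_0/10$ outside $B(y(0),L)$ at time $0$. Since $\psi$ is uniformly continuous in $L^2$, there is $\tau_0>0$ with $\|\rho(t)-\rho(t')\|_{L^1}\le m_0/10$ for $|t-t'|\le\tau_0$. Define
$$
Z(t)=\Big\{x\in\R^3:\ \int_{B(x,L)}\rho(t)>\frac{m_0}2\Big\}.
$$

\begin{lemma}\label{Z}
There is a function $d(t)\to\infty$ such that, for large $t$:
\begin{itemize}
\item[(i)] if $|t-t'|\le\tau_0$, each point of $Z(t)$ is within $2L$ of a point of $Z(t')$;
\item[(ii)] the distance between two points of $Z(t)$ is at most $5L$ or at least $d(t)$.
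\end{itemize}
\end{lemma}

\begin{proof}
It suffices to argue along subsequences of arbitrary sequences $t_n\to\infty$ and $x_n\in Z(t_n)$. The corresponding limit has charge at least $m_0/2$ in $B_L$, so its center $y=y(0)$ satisfies $|y|\le2L$. Its charge in $B(y,L)$ is at least $9m_0/10$. Hence $x_n+y\in Z(t')$ for large $n$ and all $|t'-t_n|\le\tau_0$, which proves (i).

If also $x_n'\in Z(t_n)$ and $x_n'-x_n\to z$, then the limit has charge at least $m_0/2$ in $B(z,L)$. So $|z-y|\le2L$ and $|z|\le4L$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The trajectories.} For large $t$, Lemma \ref{Z}(ii) shows that being within $5L$ is an equivalence relation on $Z(t)$. There are at most $2M/m_0$ classes. By Lemma \ref{Z}(i), used in both directions, the classes at two times with $|t-t'|\le\tau_0$ are in bijection. So their number is a constant $J$ for $t\ge s_0$, and they can be labelled consistently.

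At each time $s_0+n\tau_0$, choose a point $x_j$ in the $j$-th class. Consecutive choices are within $7L$ of each other. Linear interpolation gives Lipschitz curves $x_j(t)$, extended as constants to $t\le s_0$, such that the $j$-th class of $Z(t)$ lies within $14L$ of $x_j(t)$. In particular, $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$.

If $V\not\equiv0$, Corollary \ref{center} shows that $0\in Z(t)$ for large $t$. Since the curves are continuous and separate, one of them stays bounded. We label it $x_1$ and replace it by $0$.

\emph{The velocities.} By \eqref{speed}, $x_j(t)/t$ is bounded as $t\to\infty$. Its set of limit points is connected. By Lemma \ref{vel}, each limit point is an atom of $\mu_\infty$ of mass at least $m_0/2$. There are finitely many such atoms, so $x_j(t)/t$ converges to some $v_j$. This proves (ii).

\emph{The profiles.} Let $\cK_j$ be the set of weak $H^1$ limit points of $\psi(t,\cdot+x_j(t))$ as $t\to\infty$. It is closed. Its elements are initial values of nonzero limit solutions with $|y(0)|\le C$. By Proposition \ref{compact}, $\cK_j$ is compact and (iii) holds.

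Let $\Psi$ be the limit solution along $(t_n,x_j(t_n))$. Its velocity is $v_j$. Along a subsequence, $x_j(t_n+t)-x_j(t_n)$ converges locally uniformly to a curve $\tilde y(t)$, and $\Psi(t,\cdot+\tilde y(t))\in\cK_j$. Hence $|\tilde y(t)-y(t)|\le C$, and \eqref{drift} gives (iv).

\emph{The remainder.} The weak topology is metrizable on bounded subsets of $H^1$. So we can choose $U_j(t)\in\cK_j$ with $\psi(t,\cdot+x_j(t))-U_j(t)\rightharpoonup0$. This defines $\cR(t)$, which is bounded in $H^1$. We claim that $\cR(t_n,\cdot+z_n)\rightharpoonup0$ for all sequences $t_n\to\infty$ and $z_n\in\R^3$.

Pass to a subsequence. If $z_n-x_j(t_n)$ converges for some $j$, the claim follows from the choice of $U_j$, (ii) and (iii). Otherwise $|z_n-x_j(t_n)|\to\infty$ for all $j$, and the bumps contribute nothing to the weak limit. The limit solution along $(t_n,z_n)$ is then zero, for if it were not, $z_n+y(0)$ would belong to $Z(t_n)$ for large $n$. This proves the claim.

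It follows that $\sup_z\int_{B(z,1)}|\cR(t)|^2\to0$. By the vanishing lemma of Lions \cite{L1}, a bounded family in $H^1$ with this property tends to zero in $L^s$ for $2<s<6$. This is (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\beta=3(p-2)/2>2$ and
$$
S(u)=E(u)-\frac1\beta Q(u)=\Big(\frac12-\frac1\beta\Big)\|\nabla u\|_2^2+\frac12\Big(1-\frac1\beta\Big)\cD(u).
$$
Suppose that $0<\|u\|_2^2\le M$ and $Q(u)\le0$. Then $u_\lambda=\lambda^{3/2}u(\lambda\,\cdot)$ satisfies $Q(u_\lambda)=0$ for some $\lambda\in(0,1]$. Hence
\begin{equation}\label{S}
S(u)\ge S(u_\lambda)=E(u_\lambda)\ge\gamma(M).
\end{equation}
Since $E(\psi)<\gamma(M)$, $Q(\psi(t))$ never vanishes. So it stays positive, and $S(\psi(t))\le E(\psi)$. Therefore $\psi$ is global and bounded.

If there were a nonzero limit solution, the function $u$ of Lemma \ref{gap} would satisfy $S(u)\le E(\psi)<\gamma(M)$, by weak lower semicontinuity. This contradicts \eqref{S}. So $J=0$ in Theorem \ref{main}.
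\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} C. O. Alves and M. Yang, \emph{Existence of positive multi-bump solutions for a Schr\"odinger-Poisson system in $\R^3$}, arXiv:1501.02930.

\bibitem{BJL} J. Bellazzini, L. Jeanjean and T. Luo, \emph{Existence and instability of standing waves with prescribed norm for a class of Schr\"odinger-Poisson equations}, Proc. London Math. Soc. 107 (2013).

\bibitem{BF} V. Benci and D. Fortunato, \emph{An eigenvalue problem for the Schr\"odinger-Maxwell equations}, Topol. Methods Nonlinear Anal. 11 (1998).

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{DT} Y. Ding and K. Tanaka, \emph{Multiplicity of positive solutions of a nonlinear Schr\"odinger equation}, Manuscripta Math. 112 (2003).

\bibitem{DM} B. Dodson and J. Murphy, \emph{A new proof of scattering below the ground state for the non-radial focusing NLS}, Math. Res. Lett. 25 (2018).

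\bibitem{Graf} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).

\bibitem{HJW} A. Hassell, Q. Jia and X. Wu, \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.

\bibitem{HN} N. Hayashi and P. I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. 120 (1998).

\bibitem{HJBV} T. Hocking, A. Joulin, F. Bach and J.-P. Vert, \emph{Clusterpath: an algorithm for clustering using convex fusion penalties}, Proc. ICML, 2011.

\bibitem{LL} E. Lenzmann and M. Lewin, \emph{Dynamical ionization bounds for atoms}, Anal. PDE 6 (2013).

\bibitem{L1} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

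\bibitem{L2} P.-L. Lions, \emph{Solutions of Hartree-Fock equations for Coulomb systems}, Comm. Math. Phys. 109 (1987).

\bibitem{LS} B. Liu and A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.

\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{Ruiz} D. Ruiz, \emph{The Schr\"odinger-Poisson equation under the effect of a nonlinear local term}, J. Funct. Anal. 237 (2006).

\bibitem{Sof} A. Soffer, \emph{Soliton dynamics and scattering}, Proc. ICM Madrid, Vol. III, 2006.

\bibitem{T1} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 1 (2004).

\bibitem{T2} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

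\end{thebibliography}

\end{document}
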